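\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\subjclass[2010]{Primary 42B05, 35P20; Secondary 11B30, 43A46.}
\keywords{Toral eigenfunctions, $\Lambda(q)$ sets, Lattice points on circles, Additive energy}

\title{Zygmund's inequality beyond $L^6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $L^2$-normalized eigenfunctions of the Laplacian on $\T^2$ are uniformly bounded in $L^q$ for some $q>6$. This settles Bourgain's conjecture at the critical exponent $q=6$ and gives the optimal bound for the threefold additive energy of any finite set of rational points on the circle.
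\end{abstract}
\maketitle

\section{Introduction}
For an integer $N\ge 1$, let $\cE_N=\{\mu\in\Z^2:|\mu|^2=N\}$. The eigenfunctions of $-\Delta$ on $\T^2=\mathbb{R}^2/\Z^2$ with eigenvalue $4\pi^2N$ are the sums
$$F=\sum_{\mu\in\cE_N}c_\mu e_\mu,\qquad e_\mu(x)=e^{2\pi i\langle \mu,x\rangle}.$$
A classical inequality of Cooke \cite{cooke} and Zygmund \cite{zygmund} states that $\norm{F}_4\le C\norm{F}_2$, where $C$ does not depend on $N$. Bourgain \cite{bourgain-moment} conjectured that
\begin{equation}\label{eq:conj}
\norm{F}_q\le C_q\norm{F}_2
\end{equation}
holds uniformly in $N$ for every $q<\infty$.

We prove \eqref{eq:conj} for $q=6$ and in a range of larger exponents, and we apply it to count additive relations between points on a circle.

\subsection{Bounds for eigenfunctions}
The exponent $6$ is critical for decoupling on a curve \cite{BD}. For frequencies on the parabola $\{(n,n^2)\}$, the analogue of \eqref{eq:conj} fails by a logarithm at $q=6$ and by a power for $q>6$; see \cite{bourgain-gafa}. Hence curvature alone cannot give \eqref{eq:conj} when $q\ge6$.

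For $q=6$, Guth, Maldague and Wang \cite{GMW} obtained \eqref{eq:conj} with the loss of a power of $\log N$. Recently, Deng, Fan, Guo, Guo and Luo \cite{DFGGL} proved a weak $L^6$ estimate without loss for the parabola. Xie and Zhang \cite{XZ} proved the corresponding estimate $\norm{F}_{6,\infty}\le C\norm{F}_2$ for the circle, and with it \eqref{eq:conj} for $q<6$. To our knowledge, the best strong estimate at the endpoint has been
\begin{equation}\label{eq:log}
\norm{F}_6\le C\big(\log(2+|\cE_N|)\big)^{\frac16}\norm{F}_2,
\end{equation}
due to Li and Yung; see \cite[Section 1.1]{XZ}. Our main result removes the logarithm and passes the critical exponent.

\begin{theorem}\label{theorem:main}
There exist absolute constants $q_0\in(6,8]$ and $C$ such that, for all $N\ge1$ and all complex coefficients $c_\mu$,
$$\Big\|\sum_{\mu\in\cE_N}c_\mu e_\mu\Big\|_{L^{q_0}(\T^2)}\le C\Big(\sum_{\mu\in\cE_N}|c_\mu|^2\Big)^{\frac12}.$$
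In particular, \eqref{eq:conj} holds for $q=6$.
\end{theorem}

\begin{remark}
1. The exponent $q_0$ is effective, but the proof gives a very small value of $q_0-6$. We do not prove \eqref{eq:conj} for all finite $q$.

2. By H\"older's inequality, Theorem \ref{theorem:main} yields the local uncertainty estimate
$$\int_E|F|^2\le C^2|E|^{1-\frac{2}{q_0}}\norm{F}_2^2$$
for every measurable $E\subset\T^2$. Here $1-\frac2{q_0}>\frac23$, whereas for the parabola no exponent larger than $\frac23$ is possible.
\end{remark}

\subsection{Additive energy}
For a finite set $S\subset\mathbb{R}^2$, let $J_k(S)$ be the number of solutions of
$$z_1+\dots+z_k=z_{k+1}+\dots+z_{2k},\qquad z_j\in S.$$
The quantity $J_3(\cE_N)$ appears in the variance of the nodal length of arithmetic random waves \cite{KKW}, and it was studied in depth by Bombieri and Bourgain \cite{BB}. Xie and Zhang \cite{XZ} proved that $J_3(\cE_N)\le C|\cE_N|^3$, together with a power saving over the bound $|\cE_N|^{2k-3}$ for $k\ge4$. Their argument uses that all the lattice points of the circle are present. For an arbitrary set $S$ of rational points on the circle, \eqref{eq:log} has the counterpart $J_3(S)\le C|S|^3\log(2+|S|)$. Theorem \ref{theorem:main} gives the following.

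\begin{corollary}\label{corollary:energy}
There exist absolute constants $\varepsilon>0$ and $C$ such that every finite set $S$ of rational points on the unit circle, and every $S\subset\cE_N$, satisfies
$$J_3(S)\le C|S|^3\qquad\mbox{and}\qquad J_k(S)\le C|S|^{2k-3-\varepsilon},\quad k\ge4.$$
\end{corollary}

The first estimate is optimal because of the diagonal solutions. Both estimates are false for the parabola.

\subsection{Gaussian integers and projections}
We identify $\Z^2$ with $\Z[i]$, so that $\cE_N=\{\mu:\mu\bar\mu=N\}$. A rational prime $p\equiv1\pmod 4$ is called \emph{split}. It factors as $p=\varpi\bar\varpi$ with non-associate Gaussian primes $\varpi$ and $\bar\varpi$, whose valuations we denote by $v$ and $\bar v$. Thus $\bar v(\kappa)=v(\bar\kappa)$. If $a=v(N)$ and $\mu\ne\nu$ belong to $\cE_N$, then $v(\mu)+\bar v(\mu)=a$ and
\begin{equation}\label{eq:chord}
N(\mu-\nu)+\mu\nu\,\overline{(\mu-\nu)}=0.
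\end{equation}
Consequently,
\begin{equation}\label{eq:val}
\bar v(\mu-\nu)=v(\mu-\nu)+a-v(\mu)-v(\nu).
\end{equation}

For a trigonometric polynomial $f$ and $A\subset\Z^2$, we write $f_A=\sum_{\mu\in A}\widehat f(\mu)e_\mu$. If $I\subset\Z^2$ is a subgroup of finite index and $I^\perp\subset\T^2$ is its annihilator, then
$$\E_If(x)=\frac1{|I^\perp|}\sum_{y\in I^\perp}f(x+y)$$
is both a conditional expectation and the Fourier projection onto $I$. We note that
\begin{equation}\label{eq:classes}
\E_I|f|^2=\sum_{\tau\in\Z^2/I}|f_\tau|^2.
\end{equation}

From now on, $6\le q\le 8$ and $s=q/2\in[3,4]$. For a non-empty set $\Lambda\subset\cE_N$, we let $K=K(\Lambda,q)$ be the least constant such that
\begin{equation}\label{eq:K}
\norm{f}_q\le K\norm{f}_2\quad\mbox{for all $f$ with spectrum in }\Lambda.
\end{equation}
It is finite because $\Lambda$ is finite.

\subsection{Structure of the paper}
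The proof examines an extremizer of \eqref{eq:K}. A suitable prime factor of $N$ divides it into two parts. Extremality forces the $L^s$ norm of the product of the normalized parts to be at least a fixed multiple of $K^2$. We show that this is impossible when $K$ and the prime are large.

In Section \ref{section:square} we estimate square functions over residue classes. The method of that section, as well as the use of the best constant for a fixed finite set, follows \cite{DFGGL}; see also \cite[Sections 2.1 and 3.1]{XZ}. Section \ref{section:HY} contains a weighted Hausdorff--Young inequality with constant less than one. It is a variant of Fournier's observation \cite{fournier} that Young's inequality improves in the absence of compact open subgroups.

Section \ref{section:bilinear} is devoted to the bilinear estimate, and in Section \ref{section:proof} we prove Theorem \ref{theorem:main} and Corollary \ref{corollary:energy}. Splitting a moment according to valuations is a device used by Chang \cite{chang}. For complete circles, it is combined with a bound for residue classes in \cite{XZ}. To treat arbitrary coefficients, we select the prime by a weighted form of the divisibility argument of Cilleruelo and C\'ordoba \cite{CC}. The two classical tools that we use without proof are stated in the Appendix.

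\section{Square functions over residue classes}\label{section:square}
The triangle inequality gives $\norm{\sum_\tau|f_\tau|^2}_s\le K^2\norm{f}_2^2$ for any partition of the spectrum. For a partition into residue classes that each carry little mass, the next lemma gives a better bound. Its constant does not depend on the prime.

\begin{lemma}\label{lemma:square}
Let $p=\varpi\bar\varpi$ be split, let $k_0\ge1$, and let $f$ have spectrum in $\{\mu\in\Lambda:v(\mu)<k_0\}$. Then, with $r=\frac{s}{s-1}$,
$$\Big\|\sum_{\tau}|f_\tau|^2\Big\|_s\le\norm{f}_2^2+C_0K^2\Big(\sum_\tau\norm{f_\tau}_2^{2r}\Big)^{\frac1r},$$
where $\tau$ runs over the residue classes modulo $\varpi^{k_0}$ and $C_0\ge1$ is absolute.
\end{lemma}

\begin{proof}
For $k\ge k_0$, let $\mathcal R_k$ be the family of residue classes modulo $\varpi^k$ that meet the spectrum of $f$. The \emph{children} of $\tau\in\mathcal R_k$ are the classes $\rho\in\mathcal R_{k+1}$ contained in $\tau$. Set
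$$m_\tau=\norm{f_\tau}_2^2,\qquad X_\tau=|f_\tau|^2-\sum_{\rho\text{ child of }\tau}|f_\rho|^2,\qquad D_k=\sum_{\tau\in\mathcal R_k}X_\tau.$$
By \eqref{eq:classes}, $D_k=(\E_{(\varpi^k)}-\E_{(\varpi^{k+1})})|f|^2$. For large $k$ we have $\E_{(\varpi^k)}|f|^2=\norm{f}_2^2$. Hence Theorem \ref{theorem:burkholder} gives
\begin{equation}\label{eq:martingale}
\Big\|\sum_{\tau\in\mathcal R_{k_0}}|f_\tau|^2\Big\|_s\le\norm{f}_2^2+C\Big(\sum_{k\ge k_0}\norm{D_k}_s^2\Big)^{\frac12}.
\end{equation}

First, we claim that
\begin{equation}\label{eq:onescale}
\norm{D_k}_s\le2\Big(\sum_{\tau\in\mathcal R_k}\norm{X_\tau}_s^r\Big)^{\frac1r}.
\end{equation}
For $\tau\in\mathcal R_k$, fix $\mu_\tau\in\tau$ in the spectrum of $f$. The valuation $v_\tau=v(\mu_\tau)$ is less than $k$, so it is shared by all the elements of $\tau$. Define
$$\Omega_\tau=\big\{\kappa\in\Z[i]:\ v(\kappa)=k,\ \ v(N\kappa+\mu_\tau^2\bar\kappa)\ge a+2k-v_\tau\big\}.$$
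Every frequency of $X_\tau$ has the form $\kappa=\mu-\nu$ with $\mu,\nu\in\tau\cap\cE_N$ and $v(\kappa)=k$. By \eqref{eq:chord},
$$N\kappa+\mu_\tau^2\bar\kappa=(\mu_\tau^2-\mu\nu)\bar\kappa.$$
Here $v(\mu_\tau^2-\mu\nu)\ge k+v_\tau$ and, by \eqref{eq:val}, $v(\bar\kappa)=a+k-2v_\tau$. Thus the spectrum of $X_\tau$ lies in $\Omega_\tau$.

Each $\kappa$ belongs to at most two of the sets $\Omega_\tau$, $\tau\in\mathcal R_k$. Indeed, if $\kappa\in\Omega_\tau$, then $v(N\kappa)=a+k<a+2k-v_\tau$, which forces $v(\bar\kappa)=a+k-2v_\tau$. If also $\kappa\in\Omega_{\tau'}$, it follows that $v_{\tau'}=v_\tau$ and, by subtraction, that
$$v(\mu_\tau-\mu_{\tau'})+v(\mu_\tau+\mu_{\tau'})\ge k+v_\tau.$$
Since $v(2\mu_\tau)=v_\tau$, one of the terms on the left is at most $v_\tau$. The other is then at least $k$, that is, $\tau'=\pm\tau$.

Let $\Pi_\tau$ be the Fourier projection onto $\Omega_\tau$. This set is the difference of two nested subgroups of finite index, so $\Pi_\tau$ has norm at most $2$ on $L^\infty$. Therefore the map $(g_\tau)\mapsto\sum_\tau\Pi_\tau g_\tau$ has norm at most $2$ from $\ell^1(L^\infty)$ to $L^\infty$, and at most $\sqrt2$ from $\ell^2(L^2)$ to $L^2$. By Theorem \ref{theorem:interpolation}, it has norm at most $2$ from $\ell^r(L^s)$ to $L^s$. This proves \eqref{eq:onescale}.

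Second, we estimate $X_\tau$. Let $\tau^*$ be a child of $\tau$ of largest mass, and write $m_{\tau^*}=(1-b_\tau)m_\tau$ and $g=f_\tau-f_{\tau^*}$. Then $\norm{g}_2^2=b_\tau m_\tau$ and
$$X_\tau=2\operatorname{Re}(f_{\tau^*}\bar g)+|g|^2-\sum_{\rho\ne\tau^*}|f_\rho|^2.$$
By H\"older's inequality and \eqref{eq:K},
\begin{equation}\label{eq:X}
\norm{X_\tau}_s\le4K^2m_\tau b_\tau^{1/2}.
\end{equation}

Finally, put $\Phi_k=\sum_{\tau\in\mathcal R_k}m_\tau^r$. Since $\frac13\le r-1\le\frac12$, we have
$$\sum_{\rho\text{ child of }\tau}m_\rho^r\le m_\tau^r(1-b_\tau)^{r-1}\le m_\tau^r\Big(1-\frac{b_\tau}3\Big).$$
Hence $\Phi_k$ is non-increasing and $\sum_{\tau\in\mathcal R_k}m_\tau^rb_\tau\le3(\Phi_k-\Phi_{k+1})$. From \eqref{eq:onescale}, \eqref{eq:X} and H\"older's inequality we obtain
$$\norm{D_k}_s^2\le64K^4\Big(\sum_{\tau\in\mathcal R_k}m_\tau^rb_\tau^{r/2}\Big)^{\frac2r}\le192K^4\Phi_{k_0}^{\frac2r-1}(\Phi_k-\Phi_{k+1}).$$
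The sum over $k$ is at most $192K^4\Phi_{k_0}^{2/r}$, and \eqref{eq:martingale} completes the proof.
\end{proof}

\section{A weighted Hausdorff--Young inequality}\label{section:HY}
With $\theta=1$, the next lemma is a consequence of the Hausdorff--Young and H\"older inequalities. The constant improves when the number of characters is small compared with the order of any non-trivial subgroup.

\begin{lemma}\label{lemma:HY}
There is an absolute constant $\theta<1$ with the following property. Let $H$ be a finite abelian group whose order is a power of a prime $p$, and let $\chi_1,\dots,\chi_n$ be distinct characters of $H$, where $3^n<p$. Let $0<w_j\le\frac14$ and $\sum_jw_j\le1$. Then, for $3\le s\le4$ and all $c_j\in\mathbb C$,
$$\Big(\frac1{|H|}\sum_{y\in H}\Big|\sum_{j=1}^nc_j\chi_j(y)\Big|^s\Big)^{\frac2s}\le\theta\sum_{j=1}^nw_j^{\frac2s-1}|c_j|^2.$$
\end{lemma}

\begin{proof}
{\it Step 1.} It is enough to consider $s=4$. Indeed, suppose that the inequality holds in this case with a constant $\theta_1<1$. The operators $T_z(d)=\sum_jw_j^{z/4}d_j\chi_j$ map $\ell^2$ to $L^2(H)$ with norm $1$ when $\operatorname{Re}z=0$, and to $L^4(H)$ with norm at most $\theta_1^{1/2}$ when $\operatorname{Re}z=1$. Theorem \ref{theorem:interpolation} at $z=2-\frac4s\ge\frac23$ gives the lemma with $\theta=\theta_1^{2/3}$.

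{\it Step 2.} We pass from characters to integers by a standard rectification argument; cf.\ \cite{BLR}. Let $\mathbf e_1,\dots,\mathbf e_n$ be the standard basis of $\Z^n$. Let $M$ be the subgroup generated by the vectors $\mathbf e_i+\mathbf e_j-\mathbf e_k-\mathbf e_l$ for which $\chi_i\chi_j=\chi_k\chi_l$. These vectors have length less than $3$.

Suppose that $\mathbf e_i-\mathbf e_j$ lies in the rational span of $M$. Cramer's rule and Hadamard's inequality give an integer $1\le\Delta\le3^n$ with $\Delta(\mathbf e_i-\mathbf e_j)\in M$. Then $(\chi_i\bar\chi_j)^\Delta=1$, and $i=j$ because $p>\Delta$. Hence some rational linear functional vanishes on $M$ and separates the vectors $\mathbf e_j$.

After clearing denominators, we obtain distinct integers $y_1,\dots,y_n$ such that $\chi_i\chi_j=\chi_k\chi_l$ implies $y_i+y_j=y_k+y_l$. Expanding the fourth power, we see that the $L^4(H)$ norm of $\sum_jc_j\chi_j$ is at most the $L^4(\T)$ norm of $\sum_j|c_j|e^{2\pi iy_jx}$.

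{\it Step 3.} We may thus regard $w$ and $c\ge0$ as functions on a finite set $Y\subset\Z$, extended by zero. Write $x=c^2w^{-1/2}$ on $Y$ and normalize so that $\sum_Yx=1$. We have to bound
$$Q(c)=\Big\|\sum_yc(y)e^{2\pi iy\,\cdot}\Big\|_{L^4(\T)}^4=\sum_{l\in\Z}\Big(\sum_yc(y)c(y+l)\Big)^2$$
by an absolute constant less than $1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:Q}
Q(c)\le\sum_{y,y'\in Y}R(y'-y)x(y)x(y'),\qquad R(l)=\sum_z\sqrt{w(z)w(z+l)}.
\end{equation}
The function $R$ is even and $R\le\sum_Yw\le1$. Applying the same bound on a subset $Z\subset Y$, we get
\begin{equation}\label{eq:QZ}
Q(c1_Z)\le\Big(\sum_Zw\Big)\Big(\sum_Zx\Big)^2.
\end{equation}

Let $W(y)=\sum_{z<y}w(z)$, and call $y,y'\in Y$ \emph{distant} if $|W(y)-W(y')|\ge\frac14$. For such a pair, split the sum defining $R(y'-y)$ into the ranges $z<y$ and $z\ge y$. Two applications of the Cauchy--Schwarz inequality give
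\begin{align*}
R(y'-y)&\le\sqrt{W(y)W(y')}+\sqrt{(1-W(y))(1-W(y'))}\\
&\le\sqrt{1-(W(y)-W(y'))^2}\le1-\frac1{32}.
\end{align*}
If the sum of $x(y)x(y')$ over the distant pairs is at least $\frac1{400}$, then \eqref{eq:Q} yields $Q(c)\le1-\frac1{12800}$.

Otherwise, there is $y_0\in Y$ such that the set $Z$ of points distant from $y_0$ satisfies $\sum_Zx\le\frac1{400}$. On $Y\setminus Z$ the function $W$ varies by less than $\frac12$, so $\sum_{Y\setminus Z}w\le\frac12+\frac14$. By the triangle inequality and \eqref{eq:QZ},
$$Q(c)^{\frac14}\le\Big(\frac34\Big)^{\frac14}+\frac1{20}<0.99.\qedhere$$
\end{proof}

\section{A bilinear estimate at a prime factor of $N$}\label{section:bilinear}

\subsection{Main result}
Let $p=\varpi\bar\varpi$ be a split prime dividing $N$, and write
$$a=v(N)=t+h+t',\qquad t,t'\ge0,\quad h\ge1,$$
with integers $t,h,t'$. We consider the sets
$$A=\{\mu\in\Lambda:v(\mu)\le t\},\qquad B=\{\mu\in\Lambda:\bar v(\mu)\le t'\}=\{\mu\in\Lambda:v(\mu)\ge t+h\}.$$
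For $j\ge1$, the \emph{cells of level $j$} in $A$ are its non-empty intersections with the residue classes modulo $\varpi^{t+jh}$. The cells of level $j$ in $B$ are defined in the same way with the modulus $\bar\varpi^{t'+jh}$. The cells of level $0$ are $A$ and $B$ themselves.

\begin{proposition}\label{prop:bilinear}
For every $0<\delta<1$ and $\Gamma\ge1$ there exist $P\ge 2$, $K_0\ge2$ and $q_0\in(6,8]$, depending only on $\delta$ and $\Gamma$, such that the following holds. Assume that $p>P$, $6\le q\le q_0$ and $K=K(\Lambda,q)\ge K_0$. Let $U$ and $V$ have spectra in $A$ and $B$, respectively, with $\norm{U}_2,\norm{V}_2\le1$. If
\begin{equation}\label{eq:spread}
\norm{U_\sigma}_2^4\le\frac\Gamma j+\frac1{K^2}
\end{equation}
for every $j\ge1$ and every cell $\sigma\subset A$ of level $j$, then
$$\norm{UV}_s\le\delta K^2.$$
\end{proposition}

We prove two lemmas first and then give the proof of the proposition.

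\subsection{Properties of the cells}
The first part of the next lemma is where we use that $p$ divides $N$. It says that a cell on one side is constant modulo the ideal that defines the \emph{next} level on the other side. This holds even at level $0$.

\begin{lemma}\label{lemma:cells}
Let $I_j=(\varpi^{t+jh}\bar\varpi^{t'+jh})$ for $j\ge1$.
\begin{enumerate}
\item For $j\ge0$, each cell of level $j$ in $A$ lies in one class modulo $\bar\varpi^{t'+(j+1)h}$, and each cell of level $j$ in $B$ lies in one class modulo $\varpi^{t+(j+1)h}$. In particular, a cell of level $j\ge1$ lies in one class modulo $I_j$.
\item Let $j\ge1$, $\mu,\mu'\in A$ and $\nu,\nu'\in B$. If $\mu+\nu\equiv\mu'+\nu'\pmod{I_j}$, then $\mu,\mu'$ belong to the same cell of level $j$, and so do $\nu,\nu'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry, it suffices to prove (1) for $A$. If $\mu\in A$, then $\bar v(\mu)\ge a-t=t'+h$, which is the case $j=0$. If $\mu\ne\mu'$ belong to the same cell of level $j\ge1$, then \eqref{eq:val} gives
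$$\bar v(\mu-\mu')\ge(t+jh)+a-2t=t'+(j+1)h.$$

We prove (2) by induction on $j$. The points $\nu,\nu'$ belong to the same cell of level $j-1$: this is trivial for $j=1$, and it follows from the induction hypothesis for $j>1$. By (1), $\nu\equiv\nu'\pmod{\varpi^{t+jh}}$. Therefore $\mu\equiv\mu'\pmod{\varpi^{t+jh}}$. The assertion for $\nu,\nu'$ is symmetric.
\end{proof}

The second lemma uses the averaging step familiar from efficient congruencing \cite{wooley}.

\begin{lemma}\label{lemma:light}
Let $j\ge1$ and $0<\eta\le1$ satisfy $K^{-2}\le\eta$ and $2C_0\eta^{1/4}\le1$. Let $f$ have spectrum in $A$, with $\norm{f_\sigma}_2^2\le\eta$ for all cells $\sigma$ of level $j$. Let $g$ have spectrum in a single cell of level $j-1$ in $B$. If $\norm{f}_2,\norm{g}_2\le1$, then
$$\norm{fg}_s\le(2C_0\eta^{\frac14})^{\frac16}K^2.$$
The same holds with $A$ and $B$ interchanged.
\end{lemma}

\begin{proof}
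Let $I=(\varpi^{t+jh})$. By Lemma \ref{lemma:cells}(1), $|g|$ is invariant under translations by $I^\perp$. Since $\sum_\sigma\norm{f_\sigma}_2^{2r}\le\eta^{r-1}$, identity \eqref{eq:classes} and Lemma \ref{lemma:square} give
$$\norm{\E_I|f|^2}_s\le1+C_0K^2\eta^{\frac1s}\le2C_0\eta^{\frac14}K^2.$$
Consequently, by H\"older's inequality and \eqref{eq:K},
$$\int|f|^2|g|^{q-2}=\int\big(\E_I|f|^2\big)|g|^{q-2}\le2C_0\eta^{\frac14}K^q.$$
With $\alpha=\frac s{q-2}<1$ we have $|fg|^s=(|f|^2|g|^{q-2})^\alpha(|f|^q)^{1-\alpha}$. Hence
$$\norm{fg}_s\le(2C_0\eta^{\frac14})^{\frac1{q-2}}K^2,$$
and it remains to note that $q-2\le6$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:bilinear}}
We remove the cells of small mass one level at a time, using Lemma \ref{lemma:light}. Only boundedly many cells survive, so Lemma \ref{lemma:HY} applies to what is left.

\begin{proof}
{\it Step 1. Choice of the constants.}
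Let $\eta_0=1$, and choose a decreasing sequence of positive numbers $\eta_j$ such that
\begin{equation}\label{eq:eta}
(2C_0\eta_j^{\frac14})^{\frac16}\le2^{-j-2}\delta\,\eta_{j-1},\qquad j\ge1.
\end{equation}
Next, fix $n$ with $3C_0\theta^{n/2}\le\delta/2$, and choose integers $0=j_0<j_1<\dots<j_n=J$ such that
$$\frac\Gamma{j_i}\le\frac{\eta_{j_{i-1}}^2}{32},\qquad 1\le i\le n.$$
Finally, choose $P$, $K_0$ and $q_0\in(6,8]$ so that
\begin{equation}\label{eq:constants}
P\ge3^{\eta_J^{-2}},\qquad K_0^{-2}\le\frac{\eta_J^2}{32},\qquad\eta_J^{-(q_0/2-3)}\le2.
\end{equation}
All these choices depend only on $\delta$ and $\Gamma$. By \eqref{eq:spread},
\begin{equation}\label{eq:quarter}
\norm{U_\sigma}_2^2\le\frac{\eta_{j_{i-1}}}4\quad\mbox{for every cell $\sigma\subset A$ of level $j_i$},\quad1\le i\le n.
\end{equation}

{\it Step 2. Removal of the cells of small mass.}
For a cell $\sigma$ of level $j\ge1$, put $m_\sigma=\norm{U_\sigma}_2^2$ if $\sigma\subset A$ and $m_\sigma=\norm{V_\sigma}_2^2$ if $\sigma\subset B$. For the cells of level $0$, put $m_\sigma=1$. Here a cell is always considered together with its level.

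The cells of level $0$ are \emph{retained}. A cell of level $j\ge1$ is retained if $m_\sigma\ge\eta_j$ and the cell of level $j-1$ containing it is retained. Each of $A$ and $B$ has at most $\eta_j^{-1}$ retained cells of level $j$. Let $U^j$ and $V^j$ be the Fourier projections of $U$ and $V$ onto the union of these cells. Then $U^0=U$, $V^0=V$ and
$$UV-U^JV^J=\sum_{j=1}^J\Big((U^{j-1}-U^j)V^{j-1}+U^j(V^{j-1}-V^j)\Big).$$
The function $U^{j-1}-U^j$ has mass less than $\eta_j$ in every cell of level $j$. The spectrum of $V^{j-1}$ meets at most $\eta_{j-1}^{-1}$ cells of level $j-1$. We apply Lemma \ref{lemma:light} to each of these cells and use \eqref{eq:eta} to get
$$\norm{(U^{j-1}-U^j)V^{j-1}}_s\le2^{-j-2}\delta K^2.$$
The term $U^j(V^{j-1}-V^j)$ satisfies the same bound, with the roles of $A$ and $B$ interchanged. Thus
\begin{equation}\label{eq:removed}
\norm{UV-U^JV^J}_s\le\frac\delta2K^2.
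\end{equation}

{\it Step 3. Iteration of the Hausdorff--Young inequality.}
Let $f=U^J$, $g=V^J$ and $\beta=1-\frac2s$. For $0\le i\le n$, define
$$S_i=\sum_{\sigma,\sigma'}(m_\sigma m_{\sigma'})^{-\beta}|f_\sigma g_{\sigma'}|^2,$$
where $\sigma\subset A$ and $\sigma'\subset B$ run over the retained cells of level $j_i$. In particular, $S_0=|fg|^2$. We claim that
\begin{equation}\label{eq:step}
\norm{S_{i-1}}_{s/2}\le\theta\norm{S_i}_{s/2},\qquad1\le i\le n.
\end{equation}

Let $I=I_{j_i}$. The group $H=I^\perp$ has order $|\Z[i]/I|$, which is a power of $p$. Fix retained cells $\sigma,\sigma'$ of level $j_{i-1}$, and let $\rho\subset\sigma$ and $\rho'\subset\sigma'$ run over the retained cells of level $j_i$. By Lemma \ref{lemma:cells}, for $x\in\T^2$ and $y\in H$,
$$f_\sigma(x+y)g_{\sigma'}(x+y)=\sum_{\rho,\rho'}f_\rho(x)g_{\rho'}(x)\chi_{\rho,\rho'}(y),$$
where the $\chi_{\rho,\rho'}$ are distinct characters of $H$. There are at most $\eta_J^{-2}$ of them. The weights
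$$w_{\rho,\rho'}=\frac{m_\rho m_{\rho'}}{m_\sigma m_{\sigma'}}$$
have sum at most $1$. Each of them is at most $\frac14$, by \eqref{eq:quarter} and the bound $m_\sigma\ge\eta_{j_{i-1}}$. Since $p>P$, Lemma \ref{lemma:HY} yields the pointwise estimate
$$\big(\E_I|f_\sigma g_{\sigma'}|^s\big)^{\frac2s}\le\theta\sum_{\rho,\rho'}w_{\rho,\rho'}^{-\beta}|f_\rho g_{\rho'}|^2.$$
We multiply by $(m_\sigma m_{\sigma'})^{-\beta}$, sum over $\sigma,\sigma'$, and apply Minkowski's inequality in $L^{s/2}(H)$. This gives $\E_I(S_{i-1}^{s/2})\le(\theta S_i)^{s/2}$, and \eqref{eq:step} follows by integration.

{\it Step 4. The last level.}
We have $S_n=G_AG_B$, where
$$G_A=\sum_\sigma m_\sigma^{-\beta}|U_\sigma|^2,\qquad G_B=\sum_{\sigma'}m_{\sigma'}^{-\beta}|V_{\sigma'}|^2,$$
and the sums are over the retained cells of level $J$. We apply Lemma \ref{lemma:square}, with $k_0=t+Jh$, to the function $\sum_\sigma m_\sigma^{-\beta/2}U_\sigma$. Its mass in $\sigma$ is $m_\sigma^{2/s}\le1$, so
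$$\norm{G_A}_s\le\eta_J^{-1}+C_0K^2\Big(\sum_\sigma m_\sigma^{\frac2{s-1}}\Big)^{\frac1r}.$$
Since $m_\sigma\ge\eta_J$ and $\sum_\sigma m_\sigma\le1$, it follows from \eqref{eq:constants} that
$$\sum_\sigma m_\sigma^{\frac2{s-1}}\le\eta_J^{-\frac{s-3}{s-1}}\le2.$$
Hence $\norm{G_A}_s\le3C_0K^2$. The same argument with $\bar\varpi$ in place of $\varpi$ applies to $G_B$. By \eqref{eq:step} and H\"older's inequality,
$$\norm{fg}_s^2=\norm{S_0}_{s/2}\le\theta^n\norm{G_A}_s\norm{G_B}_s\le\theta^n(3C_0K^2)^2.$$
Therefore $\norm{U^JV^J}_s\le\frac\delta2K^2$. Together with \eqref{eq:removed}, this proves the proposition.
\end{proof}

\section{Proof of the main results}\label{section:proof}

\subsection{Choice of the prime}
The next lemma provides a prime factor of $N$ at which two random frequencies are, on average, not congruent to a high order. It will be the source of condition \eqref{eq:spread}. For a split prime $p=\varpi\bar\varpi$ and distinct $\mu,\nu\in\cE_N$, put
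$$d_p(\mu,\nu)=v(\mu-\nu)-\min\big(v(\mu),v(\nu)\big)\ge0,\qquad\Delta_p(\mu,\nu)=|v(\mu)-v(\nu)|.$$
By \eqref{eq:val}, the exponent of $p$ in the rational number $|\mu-\nu|^2/N$ equals
\begin{equation}\label{eq:exponent}
v(\mu-\nu)+\bar v(\mu-\nu)-a=2d_p(\mu,\nu)-\Delta_p(\mu,\nu).
\end{equation}
The number $\Delta_p$ does not change when $\varpi$ and $\bar\varpi$ are interchanged. By \eqref{eq:exponent}, neither does $d_p$.

\begin{lemma}\label{lemma:prime}
Let $\Lambda\subset\cE_N$ have at least two points and diameter less than $\sqrt N$, and let $w_\mu>0$ for $\mu\in\Lambda$. Then there is a split prime $p$ dividing $N$ such that
\begin{equation}\label{eq:prime}
2\sum_{\mu\ne\nu}w_\mu w_\nu d_p(\mu,\nu)<\sum_{\mu\ne\nu}w_\mu w_\nu\Delta_p(\mu,\nu).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu\ne\nu$ belong to $\Lambda$. A prime that does not divide $N$ has non-negative exponent in $|\mu-\nu|^2/N$. The same is true for a prime that is not split. Indeed, it lies below a single Gaussian prime, at which $\mu$ and $\nu$ have the same valuation. Since $|\mu-\nu|^2/N<1$, formula \eqref{eq:exponent} gives
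$$\sum_{p\mid N,\ p\text{ split}}\big(2d_p(\mu,\nu)-\Delta_p(\mu,\nu)\big)\log p<0.$$
We multiply by $w_\mu w_\nu$ and sum over $\mu\ne\nu$. At least one prime then makes a negative contribution.
\end{proof}

\subsection{Extremizers}
We also need two consequences of the Euler--Lagrange equation for \eqref{eq:K}.

\begin{lemma}\label{lemma:extremal}
Let $u=\sum_{\mu\in\Lambda}c_\mu e_\mu$ satisfy $\norm{u}_2=1$ and $\norm{u}_q=K$.
\begin{enumerate}
\item We have $|c_\mu|\le K^{-1}$ for all $\mu$.
\item Let $I\subset\Z^2$ be a subgroup of finite index and let $B=\Lambda\setminus I$. Assume that $m=\norm{u_B}_2^2$ satisfies $0<m\le\frac12$, and put $V=m^{-1/2}u_B$. Then
$$\norm{u_IV}_s\ge c_0K^2,$$
where $0<c_0<1$ is an absolute constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Psi(z)=|z|^{q-2}z$. Since $u$ maximizes $\norm{\cdot}_q^q$ on the unit sphere of a finite-dimensional Hilbert space,
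\begin{equation}\label{eq:EL}
\int\Psi(u)\bar e_\mu=K^qc_\mu,\qquad\mu\in\Lambda.
\end{equation}
The left-hand side is at most $\norm{u}_{q-1}^{q-1}\le K^{q-1}$ in absolute value, which proves (1).

For (2), we use the elementary inequality
$$|\Psi(z+w)-\Psi(z)|\le\frac32|w|^{q-1}+C_1|z|^{q-2}|w|,\qquad C_1=7\cdot101^6.$$
It follows from the triangle inequality when $|z|\le|w|/100$, and from the mean value theorem otherwise. The function $\Psi(u_I)$ is invariant under $I^\perp$. Its spectrum therefore lies in $I$, and it is orthogonal to $u_B$. Since $u=u_I+u_B$, equation \eqref{eq:EL} gives
$$mK^q=\int\big(\Psi(u_I+u_B)-\Psi(u_I)\big)\bar u_B\le\frac32m^{\frac q2}K^q+C_1m\int|u_I|^{q-2}|V|^2.$$
Here $\frac32m^{q/2}\le\frac38m$. By H\"older's inequality, we conclude that
$$\frac12K^q\le C_1\norm{u_I}_q^{q-4}\norm{u_IV}_s^2\le C_1K^{q-4}\norm{u_IV}_s^2.$$
This is (2) with $c_0=(2C_1)^{-1/2}$.
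\end{proof}

\subsection{Proofs of Theorem \ref{theorem:main} and Corollary \ref{corollary:energy}}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Let $L=\lceil4/c_0^2\rceil$. Let $P$, $K_0$ and $q_0$ be given by Proposition \ref{prop:bilinear} for $\delta=c_0/4$ and $\Gamma=2L$. These are absolute constants. We take $q=q_0$.

{\it Step 1.} Call a non-empty set $\Lambda\subset\cE_N$ \emph{reduced} if its diameter is less than $\sqrt N$ and, for every split prime $p\le P$, the valuation $v$ is constant on $\Lambda$. It suffices to prove that
\begin{equation}\label{eq:goal}
K(\Lambda,q)<K_0\quad\mbox{for every reduced set }\Lambda.
\end{equation}
Indeed, dividing the circle into seven equal arcs gives sets of diameter less than $\sqrt N$, at the cost of a factor $\sqrt7$. Next, if $f$ has spectrum in $\cE_N$, its part with $v=k$ is $(\E_{(\varpi^k)}-\E_{(\varpi^{k+1})})f$. By Theorem \ref{theorem:burkholder},
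$$\norm{f}_q^2\le C\sum_{k\ge0}\norm{f_{\{v=k\}}}_q^2.$$
We apply this once for each split prime $p\le P$. The resulting pieces are orthogonal and have reduced spectra, so \eqref{eq:goal} implies the theorem.

{\it Step 2.} Suppose that $\Lambda$ is reduced and $K=K(\Lambda,q)\ge K_0$. Let $u=\sum c_\mu e_\mu$ be an extremizer of \eqref{eq:K} with $\norm{u}_2=1$. Replacing $\Lambda$ by the spectrum of $u$ does not change $K$, so we may assume that $w_\mu=|c_\mu|^2>0$ on $\Lambda$. We call $\sum_{\mu\in S}w_\mu$ the mass of a set $S\subset\Lambda$.

Since $K>1$, the set $\Lambda$ has at least two points. Let $p=\varpi\bar\varpi$ be given by Lemma \ref{lemma:prime}. By \eqref{eq:prime}, $v$ is not constant on $\Lambda$, and therefore $p>P$. Let $v_-<v_+$ be the extreme values of $v$ on $\Lambda$, and put $D=v_+-v_-$. Then \eqref{eq:prime} gives
\begin{equation}\label{eq:depth}
2\sum_{\mu\ne\nu}w_\mu w_\nu d_p(\mu,\nu)\le D.
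\end{equation}

{\it Step 3.} We now choose $t$ and $h$. After interchanging $\varpi$ and $\bar\varpi$ if necessary, we may assume that the set $\{v>\frac{v_-+v_+}2\}$ has mass at most $\frac12$. Put $t_0=\lfloor\frac{v_-+v_+}2\rfloor$, so that $v_+-t_0=\lceil D/2\rceil$. We claim that there are integers $t\ge t_0$ and $h\ge1$ such that
\begin{equation}\label{eq:window}
t+h\le v_+,\qquad D\le4Lh,\qquad W=\{\mu\in\Lambda:t<v(\mu)<t+h\}\mbox{ has mass at most }\frac1L.
\end{equation}
If $\lceil D/2\rceil<L$, we take $t=t_0$ and $h=1$, and then $W$ is empty. Otherwise, let $h=\lfloor\lceil D/2\rceil/L\rfloor\ge\frac D{4L}$. The $L$ choices $t=t_0+ih$, $0\le i<L$, give disjoint sets $W$, so one of them satisfies \eqref{eq:window}.

Define $t'=a-t-h\ge0$, and let $A$ and $B$ be as in Section \ref{section:bilinear}. Then $\Lambda$ is the disjoint union of $A$, $W$ and $B$. The mass $m$ of $B$ is positive because $t+h\le v_+$, and $m\le\frac12$ because $t+h\ge t_0+1$. We set
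$$U=u_A,\qquad V=m^{-\frac12}u_B.$$

{\it Step 4.} We have $B=\Lambda\setminus I$ with $I=(\bar\varpi^{t'+1})$, and $u_I=U+u_W$. By \eqref{eq:K} and \eqref{eq:window}, $\norm{u_WV}_s\le L^{-1/2}K^2\le\frac{c_0}2K^2$. Thus Lemma \ref{lemma:extremal}(2) yields
\begin{equation}\label{eq:lower}
\norm{UV}_s\ge\frac{c_0}2K^2.
\end{equation}

On the other hand, let $\sigma\subset A$ be a cell of level $j\ge1$. Any two distinct points $\mu,\nu\in\sigma$ satisfy $d_p(\mu,\nu)\ge jh$. By \eqref{eq:depth}, \eqref{eq:window} and Lemma \ref{lemma:extremal}(1),
$$\norm{U_\sigma}_2^4=\sum_{\substack{\mu,\nu\in\sigma\\ \mu\ne\nu}}w_\mu w_\nu+\sum_{\mu\in\sigma}w_\mu^2\le\frac D{2jh}+\frac1{K^2}\le\frac{2L}j+\frac1{K^2}.$$
This is \eqref{eq:spread} with $\Gamma=2L$. Proposition \ref{prop:bilinear} now gives $\norm{UV}_s\le\frac{c_0}4K^2$, contradicting \eqref{eq:lower}. Hence \eqref{eq:goal} holds.
\end{proof}

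\begin{proof}[Proof of Corollary \ref{corollary:energy}]
After clearing denominators, we may assume that $S\subset\cE_N$. Let $F=\sum_{\mu\in S}e_\mu$, so that $J_k(S)=\norm{F}_{2k}^{2k}$. The bound for $J_3(S)$ follows from $\norm{F}_6\le\norm{F}_{q_0}\le C|S|^{1/2}$. For $k\ge4$,
$$J_k(S)\le\norm{F}_\infty^{2k-q_0}\norm{F}_{q_0}^{q_0}\le C^{q_0}|S|^{2k-\frac{q_0}2},$$
which is the second estimate with $\varepsilon=\frac{q_0}2-3$.
\end{proof}

\section{Appendix. Martingale and interpolation inequalities}
We state the two classical results in the form in which they were used. The first one follows from Burkholder's square function inequality and the triangle inequality in $L^{\ell/2}$.

\begin{theorem}[Burkholder \cite{burkholder}]\label{theorem:burkholder}
Let $\E_0,\dots,\E_n$ be the conditional expectations with respect to a decreasing sequence of $\sigma$-algebras on a probability space. Then, for $2\le\ell\le8$ and $f\in L^\ell$,
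$$\norm{\E_0f-\E_nf}_\ell\le C\Big(\sum_{k=0}^{n-1}\norm{\E_kf-\E_{k+1}f}_\ell^2\Big)^{\frac12},$$
where $C$ is an absolute constant.
\end{theorem}

\begin{theorem}[Riesz--Thorin--Stein; see \cite{BP,stein}]\label{theorem:interpolation}
Let $0\le\alpha\le1$. For exponents $x_0,x_1\in[1,\infty]$, define $x_\alpha$ by $\frac1{x_\alpha}=\frac{1-\alpha}{x_0}+\frac\alpha{x_1}$. All sequence spaces below are finite-dimensional.
\begin{enumerate}
\item If a linear operator maps $\ell^{r_i}(L^{s_i})$ to $L^{s_i}$ with norm at most $M_i$ for $i=0,1$, then it maps $\ell^{r_\alpha}(L^{s_\alpha})$ to $L^{s_\alpha}$ with norm at most $M_0^{1-\alpha}M_1^\alpha$.
\item Let $H$ be a finite probability space, and let $T_z$ be a family of linear maps from $\ell^2$ to functions on $H$ that is entire in $z$ and bounded for $0\le\operatorname{Re}z\le1$. If $\norm{T_z}_{\ell^2\to L^{s_i}}\le M_i$ whenever $\operatorname{Re}z=i$, $i=0,1$, then $\norm{T_\alpha}_{\ell^2\to L^{s_\alpha}}\le M_0^{1-\alpha}M_1^\alpha$.
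\end{enumerate}
\end{theorem}

\end{document}
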